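\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{{\rm d}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\ess}{{\rm ess}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\lp}{\langle}
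\newcommand{\rp}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{Spectral gap and limit theorems for H\'enon-Sibony maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any complex H\'enon map. We construct a norm on the H\"older functions on the support of its equilibrium measure for which $f$ acts with a spectral gap, stable under perturbation by H\"older weights. This answers a question of Bianchi and Dinh. We deduce the Berry-Esseen theorem, the local limit theorem and the almost sure invariance principle for plurisubharmonic observables, bounded or not. The results are proved for all H\'enon-Sibony maps of $\C^k$, and for all automorphisms of compact K\"ahler manifolds with simple action on cohomology.
\end{abstract}

\maketitle

\section{Introduction}

A complex H\'enon map has a unique measure of maximal entropy $\mu$, its \emph{equilibrium measure}, and this measure is Bernoulli \cite{BLS}. No uniform hyperbolicity is available in general, and the quantitative study of $\mu$ has advanced one property at a time. Dinh \cite{Dinh} proved that correlations of H\"older observables decay exponentially. Bianchi-Dinh \cite{BD-henon} obtained exponential mixing of all orders and the central limit theorem. Vergamini-Wu \cite{VW} extended both results to \emph{d.s.h.}\ observables, that is, to differences of quasi-plurisubharmonic functions. Parallel results hold for automorphisms of compact K\"ahler manifolds \cite{BD-kahler,VW-kahler}.

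For Anosov maps \cite{BKL,GL} and for endomorphisms of $\P^k$ \cite{BD-gafa}, such properties and many finer ones have a single source: a \textbf{spectral gap} for a transfer operator, which persists when the operator is given a weight. In the problem list \cite[Question 37]{list}, Bianchi and Dinh ask whether a norm with this property exists for a general H\'enon map. They also ask for the large deviation principle, the local limit theorem and the almost sure invariance principle \cite[Problems 6 and 7]{list}, and raise the same questions in higher dimension. In this paper we construct such a norm, and we derive these limit theorems for $\mu$.

\smallskip

We work in either of the following settings, where $X$ has dimension $k$.
\begin{itemize}
\item[(H)] $X=\P^k$, $X_0=\C^k$, and $f$ is a \emph{H\'enon-Sibony map}: a polynomial automorphism of $\C^k$ such that the indeterminacy sets of $f$ and $f^{-1}$ in $\P^k$ are non-empty and disjoint.
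\item[(K)] $X=X_0$ is a compact K\"ahler manifold, and $f$ is an automorphism with \emph{simple action on cohomology}: one dynamical degree $d_p$ exceeds all the others, and it is a simple eigenvalue of $f^*$ on $H^{p,p}(X)$, the only one of maximal modulus.
\end{itemize}
In case (H) too, one dynamical degree $d_p$ exceeds the others. We set
$$\delta:=\max_{q\ne p}d_q/d_p<1\qquad\text{and}\qquad J:=\supp(\mu).$$
For a H\'enon map of degree $d$ on $\C^2$, we have $\delta=1/d$. Here is our main result.

\begin{theorem}\label{thm-gap}
Let $f$ be as in {\rm (H)} or {\rm (K)}, and let $\mu$ be its equilibrium measure. Fix $0<\gamma\le1$ and $\delta^{\gamma/4}<\theta<1$. There are a norm $\|\cdot\|_\cB$ on the space $\Cc^\gamma(J)$ of complex $\gamma$-H\"older functions on $J$, and constants $C>0$ and $0<\rho<1$, such that for all $g,u\in\Cc^\gamma(J)$:
\begin{enumerate}[label={\rm(\roman*)}]
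\item $|\lp\mu,u\rp|\le C\|u\|_\cB$, $\ \|u\|_\cB\le C\|u\|_{\Cc^\gamma}$, and $\|gu\|_\cB\le C\|g\|_{\Cc^\gamma}\|u\|_\cB$;
\item $\|u\circ f^n-\lp\mu,u\rp\|_\cB\le C\rho^n\|u\|_\cB$ for every $n\ge0$;
\item on the completion $\cB$ of $\Cc^\gamma(J)$, the essential spectral radius of the weighted operator $U_g:u\mapsto g\cdot(u\circ f)$ is at most $\theta\max_J|g|$.
\end{enumerate}
\end{theorem}

Assertion (ii) is the spectral gap. By (i), $U_g$ depends holomorphically on $g$, so the gap persists for all H\"older weights close to $1$. Assertion (iii) is not perturbative: it holds for every complex weight, and the bound involves $f$ only through its dynamical degrees. Applied to $f^{-1}$, the theorem gives the same statements for the push-forward $f_*$.

We mention two recent lines of work based on Pesin theory. Buzzi-Crovisier-Sarig \cite{BCS} obtained a spectral gap on a symbolic model, hence large deviations and the invariance principle for H\"older observables, for \emph{strongly positively recurrent} diffeomorphisms. They verified this hypothesis for smooth maps of closed real surfaces with positive entropy. Burguet-Liao-Tong \cite{BLT} verified it in higher dimension when the entropy exceeds the second largest of the uniform growth rates of the exterior powers of $Df^n$. We make no such assumption, and we use no coding. For H\'enon maps of $\C^2$, De Th\'elin-Dinh-Kaufmann \cite{DDK} developed a quantitative Pesin theory and proved that periodic points equidistribute exponentially fast.

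\smallskip

The anisotropic spaces of \cite{BKL,GL} are built from stable and unstable cones, which we do not have. We replace the cones by the \textbf{de Rham complex}. The transfer operator acts on forms of degree $2p$. For a norm defined through domination by positive closed forms, the inequality $\delta<1$ makes it contract the forms of degrees $2p+1$ and $2p-1$. So it contracts the differential of every $2p$-form, and the primitive of every exact one. These two facts play the roles of expansion and contraction. We give the forms a positive fractional regularity in the first sense and a negative one in the second, and a homotopy formula shows that what is not contracted is compact.

Several ingredients come from earlier work. Norms defined by domination, and regularization by kernels on $X\times X$, are due to Dinh-Sibony \cite{DS04,DS06}. Interpolation of such norms is central in \cite{BD-gafa}. Our space is a fractional relative of the normal and flat currents of \cite{Federer}. For Anosov diffeomorphisms, the relation between resonances and the de Rham complex is studied by Galli \cite{Galli}.

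\medskip

We now turn to the limit theorems. Write $S_n\varphi:=\sum_{j=0}^{n-1}\varphi\circ f^j$.

\begin{definition}\rm
A real function $\varphi$ is \emph{aperiodic} if there are no real numbers $t\ne0$ and $c$, and no measurable function $h$ of modulus $1$, such that $e^{it\varphi}=e^{ic}\,h/(h\circ f)$ $\mu$-almost everywhere.
\end{definition}

\begin{theorem}\label{thm-limit}
Let $f$ and $\mu$ be as in Theorem \ref{thm-gap}. Let $\varphi$ be a real function on $X$, either d.s.h.\ or H\"older continuous, with $\lp\mu,\varphi\rp=0$. Then $\sigma^2:=\lim n^{-1}\lp\mu,(S_n\varphi)^2\rp$ exists, and it vanishes if and only if $\varphi$ is a coboundary in $L^2(\mu)$. Moreover:
\begin{enumerate}[label={\rm(\roman*)}]
\item \textbf{Berry-Esseen theorem}. If $\sigma>0$, then
$$\sup_{x\in\R}\Big|\mu\Big\{\frac{S_n\varphi}{\sigma\sqrt n}\le x\Big\}-\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-t^2/2}\,\dd t\Big|=O(n^{-1/2}).$$
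\item \textbf{Local limit theorem}. If $\varphi$ is aperiodic, then $\sigma>0$ and, for every bounded interval $I$,
$$\sup_{x\in\R}\Big|\sigma\sqrt{2\pi n}\;\mu\{S_n\varphi\in x+I\}-|I|\,e^{-x^2/(2\sigma^2n)}\Big|\longrightarrow0.$$
\item \textbf{Almost sure invariance principle}. For every $\eps>0$, the process $(S_n\varphi)$ can be realized on a probability space together with a standard Brownian motion $B$, in such a way that $S_n\varphi=\sigma B(n)+o(n^{1/4+\eps})$ almost surely.
\item \textbf{Large deviations}. If $\varphi$ is H\"older continuous and $\sigma>0$, there is a real analytic function $\mathcal I(x)=x^2/(2\sigma^2)+O(x^3)$ such that $n^{-1}\log\mu\{S_n\varphi>nx\}\to-\mathcal I(x)$ for all small $x>0$.
\end{enumerate}
\end{theorem}

For H\"older observables this follows from Theorem \ref{thm-gap} by the classical method of Nagaev and Guivarc'h \cite{HH}. For d.s.h.\ observables, analytic perturbation is impossible. Indeed, let $a$ be a fixed point of a H\'enon horseshoe and let $\varphi=\log\|z-a\|$. Then $S_n\varphi\le n\varphi+C_n$ on $J$, so for every $t>0$ the function $e^{-tS_n\varphi}$ fails to be integrable when $n$ is large. We will instead expand $e^{itS_n\varphi}$ into a renewal series of operators with smooth weights.

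\medskip

\noindent\textbf{Notations.}
We write $A\lesssim B$ when $A\le CB$ for a constant $C$, and subscripts indicate further parameters on which $C$ may depend. We fix a K\"ahler form $\omega$ on $X$, equal to the Fubini-Study form in case (H). The mass of a positive $(q,q)$-current $S$ is $\|S\|:=\lp S,\omega^{k-q}\rp$. Forms have complex coefficients, and $\|\cdot\|_{\Cc^{-1}}$ is the norm on currents dual to the $\Cc^1$ norm. When $\gamma=1$, $\Cc^\gamma$ means Lipschitz. For an operator $V$, $\|V\|$ is its norm and $\|V\|_\ess$ is its distance to the compact operators.

\section{Preliminaries}

\subsection{Pluripotential theory}

Let $\alpha,S,S'$ be smooth forms of bidegrees $(q,q')$, $(q,q)$, $(q',q')$ on a complex manifold. We write $\alpha\prec(S,S')$ if, at each point, there are finitely many $(q,0)$-covectors $\xi_j$ and $(q',0)$-covectors $\xi'_j$ with
$$\alpha=\sum\xi_j\wedge\overline{\xi'_j},\qquad S=\sum i^{q^2}\xi_j\wedge\overline{\xi_j},\qquad S'=\sum i^{q'^2}\xi'_j\wedge\overline{\xi'_j}.$$
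In coordinates, this says that the Hermitian matrix with diagonal blocks $S,S'$ and off-diagonal block $\alpha$ is positive semi-definite. So these triples form a closed convex cone, and $|\alpha|$ is bounded by a constant times the sum of the traces of $S$ and $S'$. If $\alpha$ has pointwise norm at most $1$ for a K\"ahler form $\Omega$, then $\alpha\prec(C\Omega^q,C\Omega^{q'})$, where $C$ depends only on the dimension.

The relation $\prec$ is preserved by holomorphic pull-backs, by wedge products of triples, and by multiplying $\alpha$ by a function of modulus at most $1$. It is also preserved by integration along the fibres of a projection $X\times X\to X$. Indeed, this integration only sees the parts of $\xi_j,\xi'_j$ which have full degree along the fibre, and we can then use the convexity of the cone.

For a smooth form $\alpha$ of pure bidegree on $X$, define
$$\|\alpha\|_*:=\inf\tfrac12\big(\|S\|+\|S'\|\big)=\inf\sqrt{\|S\|\,\|S'\|},$$
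where the infima are over smooth \textbf{closed} forms $S,S'$ on $X$ with $\alpha\prec(S,S')$. They agree because $(S,S')$ can be replaced by $(tS,S'/t)$. For a general form, we add the norms of its components. By the remarks above, this is a norm, and for all smooth forms $\alpha,\xi$ we have
\begin{equation}\label{star}
\|\alpha\|_{L^1}\lesssim\|\alpha\|_*\lesssim\|\alpha\|_\infty\qquad\text{and}\qquad\|\xi\wedge\alpha\|_*\lesssim\|\xi\|_\infty\|\alpha\|_*.
\end{equation}

We need a version of de Rham's regularization which respects this norm.

\begin{proposition}\label{prop-kernel}
There are operators $P_l,Q_l$, $l\ge0$, on the smooth forms of $X$, of degrees $0$ and $-1$ respectively, such that $P_l\dd=\dd P_l$, the series $K_l\alpha:=\sum_{j\ge l}Q_j\alpha$ converges in $\Cc^\infty$, and
\begin{equation}\label{homotopy}
1-P_l=\dd K_l+K_l\dd.
\end{equation}
Moreover, uniformly in $l$ and $\alpha$,
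$$\|P_l\alpha\|_*+\|Q_l\alpha\|_*\lesssim\|\alpha\|_*,\quad\ \|P_l\alpha\|_\infty+2^l\|Q_l\alpha\|_\infty\lesssim\|\alpha\|_\infty,\quad\ \|P_l\alpha\|_{\Cc^2}\lesssim2^{(2k+3)l}\|\alpha\|_{\Cc^{-1}}.$$
\end{proposition}

\begin{proof}
Let $\Theta$ be a Thom form of $TX$ supported in the open unit ball bundle, that is, a closed $2k$-form with fibre integral $1$. Let $m_2$ be the multiplication by $2$ in the fibres. The homotopy formula for dilations gives $m_2^*\Theta-\Theta=\dd\Xi$, where $\Xi$ is a smooth $(2k-1)$-form supported in the same bundle. Fix a small $t_0>0$ and put $t=t_02^{-l}$. Let $\Theta_l,\Xi_l$ be the pull-backs of $\Theta,\Xi$ to $X\times X$ by
$$\Phi_t(x,y):=(x,t^{-1}\exp_x^{-1}y).$$
They are supported in $\{\varrho<t^2\}$, where $\varrho$ is the squared distance between $x$ and $y$. With $\pi_1,\pi_2$ the two projections, set
$$P_l\alpha:=(\pi_1)_*(\Theta_l\wedge\pi_2^*\alpha)\qquad\text{and}\qquad Q_l\alpha:=(\pi_1)_*(\Xi_l\wedge\pi_2^*\alpha).$$
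Then $P_l$ commutes with $\dd$, and $P_{l+1}-P_l=\dd Q_l+Q_l\dd$.

The forms $P_l\alpha$ and $Q_l\alpha$ are the fibre integrals on $TX$ of $\Theta\wedge E_t^*\alpha$ and $\Xi\wedge E_t^*\alpha$, where $E_t(x,v)=\exp_x(tv)$. These integrals are smooth in $(t,x)$, and they equal $\alpha$ and $0$ at $t=0$. This gives the convergence of the series, and \eqref{homotopy}. We have $|\Theta_l|\lesssim t^{-2k}$, $|\Xi_l|\lesssim t^{1-2k}$ and $\|\Theta_l\|_{\Cc^3}\lesssim t^{-2k-3}$, while a ball of radius $t$ has volume $O(t^{2k})$. The last two estimates of the statement follow.

For the first one, put $\widetilde\omega:=\pi_1^*\omega+\pi_2^*\omega$. We claim that there is a K\"ahler form $\Omega_l$ on $X\times X$, cohomologous to a fixed multiple of $\widetilde\omega$, for which $\Theta_l$ and $\Xi_l$ are bounded uniformly in $l$. Assume this, and let $\alpha\prec(S,S')$ with $S,S'$ closed. The contribution to $P_l\alpha$ or $Q_l\alpha$ of the $(q,q')$-component of the kernel is then dominated, up to a constant, by the closed forms $(\pi_1)_*(\Omega_l^q\wedge\pi_2^*S)$ and $(\pi_1)_*(\Omega_l^{q'}\wedge\pi_2^*S')$. Their masses are computed in cohomology, so they are $O(\|S\|)$ and $O(\|S'\|)$, as desired.

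We now prove the claim. The blow-up of $X\times X$ along the diagonal is K\"ahler. Hence there is a function $u$, smooth off the diagonal, with $\ddc u\ge-C\widetilde\omega$ and $|u-\log\varrho|\le C_0$, see \cite[Lemma 2.1]{DP}. Put
$$v_t:=\tfrac12\log\big(t^2(t^2+\varrho)\big)+C_0+2.$$
Then $v_t\ge u+2$ on $\{\varrho\le t^2\}$, and $v_t\le u-2$ on $\{\varrho=At^2\}$ for a large constant $A$. In a chart, use the holomorphic coordinates $(x,w)$ given by $y=x+tw$. As $t\to0$, $\varrho/t^2$ converges in $\Cc^2_{\rm loc}$ to a positive Hermitian form in $w$ which depends smoothly on $x$. So on $\{\varrho\le At^2\}$ the complex Hessian of $v_t$ in $(x,w)$ is bounded, and it is uniformly positive in the $w$-directions. Increasing $C$, we get on this set
$$\ddc v_t\ge c\,\ddc\|w\|^2-C\widetilde\omega\qquad\text{with }c>0.$$
Let $u_t$ be the regularized maximum of $u$ and $v_t$ on $\{\varrho\le At^2\}$, extended by $u$ outside. It is smooth, it satisfies $\ddc u_t\ge-C\widetilde\omega$, and it equals $v_t$ on $\{\varrho\le t^2\}$. Thus $\Omega_l:=(C+1)\widetilde\omega+\ddc u_t$ is a K\"ahler form which, on $\{\varrho\le t^2\}$, dominates a fixed multiple of the Euclidean metric in $(x,w)$. In these coordinates the differential of $\Phi_t$ is bounded uniformly in $t$. The claim follows.
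\end{proof}

The only property of the observables that we will use is the following one.

\begin{definition}\label{def-adm}\rm
A real function $\varphi$ is \emph{admissible} for a probability measure $\nu$ on $X$ if there are $a>0$ and smooth real functions $\varphi_m$, $m\ge1$, such that
$$\|\varphi_m\|_\infty\lesssim m,\qquad\|\varphi_m\|_{\Cc^1}\lesssim e^m,\qquad\|\varphi-\varphi_m\|_{L^1(\nu)}\lesssim e^{-am}.$$
\end{definition}

By Markov's inequality, such a function has exponential tails, so it belongs to $L^q(\nu)$ for all finite $q$. Recall that if $\nu$ is \emph{moderate} in the sense of \cite{DNS}, then every quasi-p.s.h.\ function has exponential tails for $\nu$.

\begin{lemma}\label{lem-adm}
Assume that $\nu$ is moderate, and locally bounded above by $(\ddc v)^k$ for some H\"older continuous p.s.h.\ function $v$. Then all real H\"older functions and all d.s.h.\ functions are admissible for $\nu$.
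\end{lemma}

\begin{proof}
For H\"older functions, use convolutions. For the second assertion, a partition of unity reduces the problem to a compact subset of a coordinate ball, and to a negative p.s.h.\ function $u$ with exponential tails. Then $u_m:=\max(u,-m)$ is exponentially close to $u$ in $L^1(\nu)$. Let $u_m+w$ be the convolution of $u_m$ with a radial kernel at scale $e^{-m/2}$. It satisfies the first two bounds of Definition \ref{def-adm}, and $w\ge0$. With nested cut-off functions $\zeta_j$, set
$$I_j:=\int\zeta_j\,w\,(\ddc v)^j\wedge\omega^{k-j}.$$
We have $I_0\lesssim me^{-m/2}$, since the gradient of $u_m$ is $O(m)$ in $L^1_{\rm loc}$. Let $\gamma'$ be the H\"older exponent of $v$, and let $v_h$ be its convolution at a small scale $h$. In $I_j$, write one factor $\ddc v$ as $\ddc v_h+\ddc(v-v_h)$, and integrate the second term by parts. By the Chern-Levine-Nirenberg and Cauchy-Schwarz inequalities, the measure $\ddc(\zeta_jw)\wedge(\ddc v)^{j-1}\wedge\omega^{k-j}$ has total variation $O(m)$. Hence $I_j\lesssim h^{-2}I_{j-1}+mh^{\gamma'}$. Choosing $h$ suitably at each step, we find that $I_k$ is exponentially small in $m$.
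\end{proof}

\subsection{Dynamical properties of the automorphisms}\label{sec-dyn}

We collect here the known facts that we need, and refer to \cite{Sibony,DS09} for case (H) and to \cite{DS10} for case (K). Fix $\tau$ with $\sqrt\delta<\tau<1$.

\begin{enumerate}[label=(F\arabic*)]
\item If $S$ is a smooth positive closed $(q,q)$-form on $X$, then $(f^n)^*S$ is a closed current on $X$ with $L^1$ coefficients, smooth on $X_0$. Its mass is $\lesssim d_p^n\|S\|$ if $q=p$, and $\lesssim(\tau^2d_p)^n\|S\|$ otherwise.
\item There are strongly positive closed \emph{Green currents} $T_+$ and $T_-$, of bidegrees $(p,p)$ and $(k-p,k-p)$, with $f^*T_+=d_pT_+$ and $f_*T_-=d_pT_-$. The measure $\mu=T_+\wedge T_-$ is an ergodic invariant probability measure with compact support in $X_0$. For some $c_0>0$, we have on $X_0$
$$d_p^{-n}(f^n)^*\omega^p\to c_0T_+\qquad\text{and}\qquad d_p^{-n}(f^n)^*\omega^p\wedge T_-\to c_0\mu.$$
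\item A closed current $R$ on $X_0$ such that $0\le R\le CT_+$ is a multiple of $T_+$.
\item The measure $\mu$ satisfies the hypotheses of Lemma \ref{lem-adm}.
\end{enumerate}

In case (H), let $d_\pm\ge2$ be the degrees of $f^{\pm1}$. Then $d_q=d_+^q$ for $q\le p$, and $d_q=d_-^{k-q}$ for $q\ge p$. The Green functions $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are locally uniform limits. They are p.s.h.\ and locally H\"older, they satisfy $G^\pm\circ f^{\pm1}=d_\pm G^\pm$, and $G:=\max(G^+,G^-)$ is proper. We have $T_+=(\ddc G^+)^p$ and $T_-=(\ddc G^-)^{k-p}$, and $G^\pm=0$ on $\supp(T_\pm)\cap\C^k$. By \cite[Theorem 5.5.4]{DS09}, $T_+$ is the only positive closed $(p,p)$-current of mass $1$ supported in the closure of $\{G^+=0\}$. Applying this to the trivial extension of $R$ to $\P^k$ gives (F3). For (F4), take $v=G^++G^-$ and see \cite{DNS}.

In case (K), $T_\pm$ and $\mu$ have H\"older continuous super-potentials. This gives the last limit in (F2) and, by \cite{DN}, property (F4). In (F3), the currents $d_p^n(f^n)_*R$ are bounded by $CT_+$, which forces the class of $R$ to be proportional to that of $T_+$. One then uses that $T_+$ is the only positive closed current in its class.

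\begin{lemma}\label{lem-pull}
Let $\alpha$ and $\xi$ be smooth forms on $X$, with $\xi$ compactly supported in $X_0$. Then
$$\|\xi\wedge d_p^{-n}(f^n)^*\alpha\|_*\lesssim\|\xi\|_\infty\|\alpha\|_*,$$
uniformly in $\alpha,\xi,n$. If $\alpha$ has no component of bidegree $(p,p)$, the right-hand side can be multiplied by $\tau^n$.
\end{lemma}

\begin{proof}
If $\alpha\prec(S,S')$, then $(f^n)^*\alpha\prec((f^n)^*S,(f^n)^*S')$ on $X_0$. In case (K), we conclude by (F1) and \eqref{star}. In case (H), we first average the two dominating currents over automorphisms of $\P^k$ close to the identity. This gives smooth closed forms with the same masses, whose matrices are positive semi-definite, and which are uniformly close to the original forms near $\supp(\xi)$. After adding arbitrarily small multiples of powers of $\omega$, they dominate $\zeta\cdot(f^n)^*\alpha$, where $\zeta$ is a cut-off function equal to $1$ on $\supp(\xi)$. We conclude as before.
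\end{proof}

In case (K), set $\chi:=1$. In case (H), fix a smooth function $0\le\chi\le1$, equal to $1$ on $\{G\le1\}$ and supported in $\{G<2\}$. Our \emph{transfer operator} acts on the smooth forms of $X$ by
$$\cL\alpha:=d_p^{-1}\,\chi\cdot f^*\alpha.$$
Thus $\cL^n\alpha=d_p^{-n}\chi_n(f^n)^*\alpha$, where $\chi_n:=\prod_{j=0}^{n-1}\chi\circ f^j$. Fix $M\ge1$ such that $\|\cL\alpha\|_\infty\le M\|\alpha\|_\infty$ in all degrees. With $\chi':=\chi\circ f^{-1}$, we have
\begin{equation}\label{cutoff}
\cL^n\alpha=\chi\cdot d_p^{-n}(f^n)^*(\chi'\alpha)\ \text{ for }n\ge2,\qquad\text{and}\qquad\chi'\cdot(\chi'\circ f^{-1})=\chi'\ \text{ on }\supp(T_-).
\end{equation}
Indeed, if $G<2$ at $x$ and at $f^{n-1}(x)$, the functional equations of $G^\pm$ give $G<1$ at all the intermediate points of the orbit. Likewise, if $G^-(x)=0$ and $G(x)<2$, then $G(f^{-1}(x))<1$.

In case (H), we will meet operators $H\cL^n$ where $H$ is built from functions $g_j\circ f^j$, $0\le j<n$, and is only defined on $X_0$. We then tacitly multiply $H$ by $\prod_{j<n}\widetilde\chi\circ f^j$, where $\widetilde\chi$ is a fixed cut-off function on $X_0$ equal to $1$ on $\supp(\chi)$. This does not change the operator. If $H=\prod_{j<n}g_j\circ f^j$ with $|g_j|\le1$, we get $\|H\|_\infty\le1$ and $\|H\|_{\Cc^1}\le C^n\max_j\|g_j\|_{\Cc^1}$.

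\section{Spectral gap for H\"older weights}\label{sec-gap}

This section contains the proof of Theorem \ref{thm-gap}. We first obtain a spectral gap on a space of forms of degree $2p$, and then transfer it to functions. Since $\theta>\delta^{\gamma/4}$, we can choose $\tau$ close to $\sqrt\delta$, then $0<s<\gamma/2$ close to $\gamma/2$, and finally $0<\eps<1$ small, so that
\begin{equation}\label{parameters}
M^\eps\,\tau^{(1-\eps)s}\le\theta.
\end{equation}
Note that $s<1/2$.

\subsection{An anisotropic space of forms}

Proposition \ref{prop-kernel} does not bound $K_l$ for the norm $\|\cdot\|_*$. So we interpolate slightly with the uniform norm. For a smooth form of any degree, set
$$[\alpha]:=\inf\Big\{\sum_j\|\alpha_j\|_*^{1-\eps}\|\alpha_j\|_\infty^\eps:\ \alpha=\sum_j\alpha_j\Big\}\qquad\text{and}\qquad[\alpha]_1:=[\alpha]+[\dd\alpha],$$
where the sums are finite and the $\alpha_j$'s are smooth. We have $\|\alpha\|_*\lesssim[\alpha]\lesssim\|\alpha\|_\infty$. An operator with norms $A_*$ and $A_\infty$ for $\|\cdot\|_*$ and $\|\cdot\|_\infty$ has norm at most $A_*^{1-\eps}A_\infty^\eps$ for $[\cdot]$. Hence \eqref{star} and Proposition \ref{prop-kernel} give
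\begin{equation}\label{bracket}
[\xi\wedge\alpha]\lesssim\|\xi\|_\infty[\alpha],\qquad[P_l\alpha]\lesssim[\alpha],\qquad[P_l\alpha]_1\lesssim[\alpha]_1,\qquad[K_l\alpha]\lesssim2^{-\eps l}[\alpha].
\end{equation}

\begin{definition}\rm
We consider two types of \emph{atoms}, each with a \emph{cost} $\kappa$ and a \emph{ratio} $0<r\le1$.
\begin{itemize}
\item Type I: a non-zero smooth $2p$-form $\beta$, with $\kappa:=[\beta]^{1-s}[\beta]_1^s$ and $r:=[\beta]/[\beta]_1$.
\item Type II: the differential $\dd\eta$ of a given non-zero smooth $(2p-1)$-form $\eta$, with $\kappa:=[\eta]^s[\eta]_1^{1-s}$ and $r:=[\eta]/[\eta]_1$.
\end{itemize}
For a smooth $2p$-form $\alpha$, let $\|\alpha\|_\cE$ be the infimum of the total costs of the finite decompositions of $\alpha$ into atoms. Let $\cE$ be the completion of the space of smooth $2p$-forms for this norm.
\end{definition}

To bound an operator on $\cE$, it suffices to bound its value on each atom in terms of the cost. For instance, since $[\beta]\le\kappa$ in type I and $[\eta]\le\kappa$ in type II, we have
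$$\|\alpha\|_{\Cc^{-1}}\lesssim\|\alpha\|_\cE\lesssim\|\alpha\|_{\Cc^1}.$$
So $\|\cdot\|_\cE$ is a norm, and there is a natural continuous map $\iota$ from $\cE$ to the space of currents. We will not need $\iota$ to be injective. By \eqref{bracket}, the $P_l$'s are uniformly bounded on $\cE$. By the last estimate of Proposition \ref{prop-kernel}, each $P_l$ is \textbf{compact} on $\cE$ and vanishes on $\ker\iota$. Unless otherwise stated, operator norms are taken on $\cE$.

\begin{lemma}\label{lem-mult}
For smooth $g$, we have $\|g\alpha\|_\cE\lesssim\|g\|_\infty^{1-2s}\|g\|_{\Cc^1}^{2s}\|\alpha\|_\cE$. Consequently, $\cE$ is a module over $\Cc^\gamma(X)$, with $\|g\alpha\|_\cE\lesssim\|g\|_{\Cc^\gamma}\|\alpha\|_\cE$. The multiplication by $g\in\Cc^\gamma(X)$ is the limit in operator norm of the multiplications by its mollifications.
\end{lemma}

\begin{proof}
Assume $\|g\|_\infty=1$ and put $N:=\|g\|_{\Cc^1}\ge1$. For an atom of type I we have $[g\beta]\lesssim[\beta]$ and $[g\beta]_1\lesssim N[\beta]_1$, so $\|g\beta\|_\cE\lesssim N^s\kappa$.

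Consider an atom $\dd\eta$ of type II. If $r\ge1/N$, we regard $g\,\dd\eta$ as an atom of type I. Its differential is $\dd g\wedge\dd\eta$, so its cost is $\lesssim N^s[\eta]_1=N^sr^{-s}\kappa\le N^{2s}\kappa$. If $r<1/N$, we write $g\,\dd\eta=\dd(g\eta)-\dd g\wedge\eta$. As $[g\eta]_1\lesssim[\eta]_1+N[\eta]\lesssim[\eta]_1$, the first term is of type II with cost $\lesssim\kappa$. The second one is of type I, with cost $\lesssim N[\eta]^{1-s}[\eta]_1^s=Nr^{1-2s}\kappa\le N^{2s}\kappa$. This proves the first assertion.

Take $2s<\gamma'<\gamma$. A dyadic decomposition of $g$ now bounds the multiplication operator by a constant times $\|g\|_{\Cc^{\gamma'}}\sum_j2^{(2s-\gamma')j}$. The other assertions follow, since the mollifications of a function in $\Cc^\gamma$ converge to it in $\Cc^{\gamma'}$.
\end{proof}

The next inequality is the key estimate of the paper.

\begin{proposition}\label{prop-key}
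There are $b>0$ and $C_1\ge1$ such that, for every smooth function $H$ on $X$ and all $n,l\ge0$, the operator $V:=H\cL^n$ is bounded on $\cE$ and satisfies
$$\|(1-P_l)V\|+\|V(1-P_l)\|\lesssim\theta^n\|H\|_\infty+C_1^n\,2^{-bl}\|H\|_{\Cc^1}.$$
In particular, we have
\begin{equation}\label{ess}
\|H\cL^n\|_\ess\lesssim\theta^n\|H\|_\infty\qquad\text{for every }H\in\Cc^\gamma(X).
\end{equation}
\end{proposition}

\begin{proof}
The commutator $V':=\dd V-V\dd$ is given by $V'\alpha=\dd(H\chi_n)\wedge d_p^{-n}(f^n)^*\alpha$, and it satisfies $\dd V'=-V'\dd$. Put
$$A_0:=M^{\eps n}\|H\|_\infty,\qquad A_1:=\tau^{(1-\eps)n}A_0,\qquad A_2:=C_1^n\|H\|_{\Cc^1},$$
with $C_1$ large. By Lemma \ref{lem-pull} and interpolation, the norm of $V$ for $[\cdot]$ is $\lesssim A_0$ in degree $2p$, and $\lesssim A_1$ in degrees $2p\pm1$. The norm of $V'$ is $\lesssim A_2$ in all degrees. We have $A_1\le A_0\le A_2$, and $A_0^{1-s}A_1^s\le\theta^n\|H\|_\infty$ by \eqref{parameters}. Let $\alpha$ be an atom with cost $\kappa$ and ratio $r$. We give two bounds for
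$$\Delta:=\|(1-P_l)V\alpha\|_\cE+\|V(1-P_l)\alpha\|_\cE.$$

\smallskip

\textbf{Bound for small $r$.} If $\alpha=\beta$ is of type I, then $[V\beta]\lesssim A_0[\beta]$ and $[V\beta]_1\lesssim A_1[\beta]_1+A_2[\beta]$. Therefore
\begin{equation}\label{typeI}
\|V\beta\|_\cE\lesssim A_0^{1-s}A_1^s\,[\beta]^{1-s}[\beta]_1^s+A_2[\beta].
\end{equation}
If $\alpha=\dd\eta$ is of type II, we write $V\dd\eta=\dd(V\eta)-V'\eta$. We have
$$[V\eta]\lesssim A_1[\eta],\quad[V\eta]_1\lesssim A_0[\eta]_1+A_2[\eta],\quad[V'\eta]\lesssim A_2[\eta],\quad[V'\eta]_1\lesssim A_2[\eta]_1.$$
Regarding $\dd(V\eta)$ as an atom of type II and $V'\eta$ as an atom of type I, we get
\begin{equation}\label{typeII}
\|V\dd\eta\|_\cE\lesssim A_0^{1-s}A_1^s\,[\eta]^s[\eta]_1^{1-s}+A_2[\eta]^{1-s}[\eta]_1^s.
\end{equation}
The last terms of \eqref{typeI} and \eqref{typeII} equal $A_2r^s\kappa$ and $A_2r^{1-2s}\kappa$. In particular, $\|V\|\lesssim A_2$. Now $1-P_l$ commutes with $\dd$, and it is uniformly bounded for $[\cdot]$, $[\cdot]_1$ and $\|\cdot\|_\cE$. So the same bounds hold for $V(1-P_l)$ and $(1-P_l)V$. With $b_0:=\min(s,1-2s)$, we obtain
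\begin{equation}\label{small-r}
\Delta\lesssim\big(\theta^n\|H\|_\infty+A_2r^{b_0}\big)\kappa.
\end{equation}

\smallskip

\textbf{Bound for large $r$.} For any smooth $2p$-form $\beta$, \eqref{homotopy} gives $(1-P_l)\beta=\dd(K_l\beta)+K_l\dd\beta$. By \eqref{bracket}, both $[K_l\beta]$ and $[K_l\dd\beta]$ are $\lesssim2^{-\eps l}[\beta]_1$. Since $\dd K_l\beta=(1-P_l)\beta-K_l\dd\beta$ and $\dd K_l\dd\beta=(1-P_l)\dd\beta$, both $[K_l\beta]_1$ and $[K_l\dd\beta]_1$ are $\lesssim[\beta]_1$. We have thus written $(1-P_l)\beta$ as the sum of an atom of each type, and
$$\|(1-P_l)\beta\|_\cE\lesssim2^{-\eps sl}[\beta]_1.$$
For both types of atoms, $[\alpha]_1\le\kappa/r$ and $[V\alpha]_1\lesssim A_2[\alpha]_1$. Applying the last inequality to $\alpha$ and to $V\alpha$, we get
\begin{equation}\label{large-r}
\Delta\lesssim A_2\,2^{-\eps sl}\kappa/r.
\end{equation}

\smallskip

We use \eqref{small-r} when $r\le2^{-\eps sl/2}$, and \eqref{large-r} otherwise. This proves the first assertion with $b:=b_0\eps s/2$. As $P_lV$ is compact, letting $l\to\infty$ gives \eqref{ess} for smooth $H$. The general case follows from Lemma \ref{lem-mult}.
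\end{proof}

\subsection{The leading eigenvalue}

We now describe the spectrum of $\cL$ outside the open unit disc, and relate it to $\mu$.

\begin{proposition}\label{prop-gap}
There are $\be\in\cE$, $\ell\in\cE^*$ and $0<\rho<1$ such that $\cL\be=\be$, $\ell\circ\cL=\ell$, and
$$\|\cL^n-\Pi\|\lesssim\rho^n,\qquad\text{where}\quad\Pi\alpha:=\ell(\alpha)\be.$$
Moreover, $\ell(u\be)=\lp\mu,u\rp$ for every $u\in\Cc^\gamma(X)$.
\end{proposition}

\begin{proof}
By \eqref{ess}, the essential spectral radius of $\cL$ is at most $\theta$. Hence the part of the spectrum in $\{|z|\ge1\}$ corresponds to a finite-dimensional invariant subspace $F$. Let $\Pi$ be the spectral projection on $F$. Then $\|\cL^n(1-\Pi)\|\lesssim\rho^n$ for some $\rho<1$. By density, $\Pi$ maps the smooth forms onto $F$.

The operator $\cL$ acts continuously on currents, so it preserves $\ker\iota$. On $\ker\iota$ we have $\cL^n=\cL^n(1-P_l)$ for all $l$, so $\cL^n$ has norm $O(\theta^n)$ there by Proposition \ref{prop-key}. It follows that $\iota$ is injective on $F$.

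Let $\alpha$ be a smooth $2p$-form and set $\alpha_n:=d_p^{-n}(f^n)^*(\chi'\alpha)$. By Lemma \ref{lem-pull} and \eqref{star}, the sequence $(\alpha_n)$ is bounded in $L^1_{\rm loc}(X_0)$. For the same reason, $\dd\alpha_n$ and the components of $\alpha_n$ of bidegree other than $(p,p)$ tend to $0$. The $(p,p)$-component of $\alpha$ is a linear combination of forms lying between $0$ and $\omega^p$ in the strong sense. So (F2) and (F3) show that every limit value of $(\alpha_n)$ is a multiple of $T_+$. By \eqref{cutoff}, the currents $\cL^n\alpha$ have bounded mass, and their limit values are multiples of $\chi T_+$.

As $\cL^n\alpha-\cL^n\Pi\alpha\to0$ and $\iota$ is injective on $F$, the powers of $\cL|_F$ are bounded. Hence $\cL|_F$ is diagonalizable with eigenvalues of modulus $1$, and $\cL^{n_j}|_F$ tends to the identity along some sequence $n_j\to\infty$. We deduce that $\iota(\Pi\alpha)=\lim\cL^{n_j}\alpha$ is a multiple of $\chi T_+$. Thus $\dim F\le1$.

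Define $\ell(\alpha):=\lp T_-,\chi'\alpha\rp$ for smooth $\alpha$. If $\beta\prec(S,S')$ has bidegree $(p,p)$ and $S,S'$ are closed, then $2|\lp T_-,\beta\rp|\le\lp T_-,S+S'\rp\lesssim\|S\|+\|S'\|$, because the middle term is computed in cohomology. Therefore
$$|\ell(\beta)|\lesssim\|\beta\|_*\qquad\text{and}\qquad|\ell(\dd\eta)|=|\lp T_-,\dd\chi'\wedge\eta\rp|\lesssim\|\eta\|_*.$$
So $\ell$ extends continuously to $\cE$. We have $\ell(\omega^p)>0$, and (F2) and \eqref{cutoff} give $\ell\circ\cL=\ell$. Hence $\ell=\ell\circ\Pi$, the space $F$ is a line, and $\cL$ is the identity on it. Let $\be\in F$ be such that $\ell(\be)=1$. The first assertion follows.

For smooth $u$, we have $\ell(\omega^p)\,\ell(u\be)=\lim\lp T_-,\chi'u\,\cL^n\omega^p\rp$. By (F2), the functional $u\mapsto\ell(u\be)$ is thus a probability measure bounded by a constant times $\mu$. It is invariant, because $(u\circ f)\be=\cL(u\be)$ when $u$ has compact support in $X_0$. By ergodicity, it equals $\mu$. Lemma \ref{lem-mult} extends the identity to $\Cc^\gamma(X)$.
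\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
Let $\cE_1$ be the closure of $\Cc^\gamma(X)\,\be$ in $\cE$. Set
$$\cE_0:=\{\alpha\in\cE_1:\ \ell(v\alpha)=0\text{ for all }v\in\Cc^\gamma(X)\}\qquad\text{and}\qquad\cB:=\cE_1/\cE_0.$$
Both $\cE_1$ and $\cE_0$ are closed and stable under multiplication by $\Cc^\gamma(X)$. They are also stable under $\Pi$ and $\cL$, because $\cL(u\alpha)=(u\circ f)\cL\alpha$ and $\ell(v\cL\alpha)=\ell((v\circ f^{-1})\alpha)$. In case (H), the compositions in these formulas are cut off outside a large ball.

By Proposition \ref{prop-gap}, $u\be\in\cE_0$ if and only if $u=0$ on $J$. Every $u\in\Cc^\gamma(J)$ extends to $X$ with the same supremum and a comparable H\"older norm. We define $\|u\|_\cB$ as the norm of the class of $u\be$, for any such extension. This is a norm, and the completion of $\Cc^\gamma(J)$ is $\cB$. The operator induced on $\cB$ by $g\cL$ is $U_g$. So (i) and (ii) follow from Lemma \ref{lem-mult} and Proposition \ref{prop-gap}.

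For (iii), extend $g$ with $\|g\|_\infty=\max_J|g|$. By \eqref{ess}, $\|(g\cL)^n\|_\ess\lesssim\theta^n\|g\|_\infty^n$. Hence the resolvent of $g\cL$ is meromorphic on $\{|z|>\theta\|g\|_\infty\}$, with principal parts of finite rank. It preserves $\cE_1$ and $\cE_0$ for large $|z|$, thus on the whole domain by analytic continuation. So it induces a resolvent for $U_g$ with the same properties. This proves (iii).
\end{proof}

\section{Limit theorems for d.s.h.\ observables}

Throughout this section, $\varphi$ is admissible for $\mu$, with $\varphi_m$ and $a$ as in Definition \ref{def-adm}. By Lemma \ref{lem-adm} and (F4), this covers the observables of Theorem \ref{thm-limit}. Set $\psi_n(t):=\lp\mu,e^{itS_n\varphi}\rp$. We will show that these characteristic functions behave as if $e^{it\varphi}$ were a H\"older weight.

\begin{proposition}\label{prop-char}
The following properties hold.
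\begin{enumerate}[label={\rm(\roman*)}]
\item There are smooth functions $\lambda$ and $c_n$ on an interval $[-t_*,t_*]$, with $\lambda(0)=1$ and $c_n$ periodic in $n$, such that $\|\psi_n-\lambda^nc_n\|_{\Cc^2}$ tends to $0$ exponentially fast.
\item If $\varphi$ is aperiodic, then $\psi_n$ tends to $0$ exponentially fast, uniformly on each compact subset of $\R\setminus\{0\}$.
\item There is $a_1>0$ such that, for all $n,n',q\ge1$ and all real $t_j$ with $|t_j|\le1$, the functions $Y:=\prod_{0\le j<n}e^{it_j\varphi\circ f^j}$ and $Y':=\prod_{n+q\le j<n+q+n'}e^{it_j\varphi\circ f^j}$ satisfy
$$|\lp\mu,YY'\rp-\lp\mu,Y\rp\lp\mu,Y'\rp|\lesssim(n+n')e^{-a_1q}.$$
\end{enumerate}
\end{proposition}

Let us first see how the limit theorems follow.

\begin{proof}[Proof of Theorem \ref{thm-limit}]
We have $\psi_n(0)=1$ and $\psi_n'(0)=0$. So Proposition \ref{prop-char}(i) gives $c_n(0)=1$, $\lambda'(0)=0$, and $\lp\mu,(S_n\varphi)^2\rp=-n\lambda''(0)+O(1)$. Hence $\sigma^2=-\lambda''(0)$. Moreover, $\sigma=0$ if and only if $(S_n\varphi)$ is bounded in $L^2(\mu)$, which is equivalent to $\varphi$ being a coboundary in $L^2(\mu)$. A coboundary is not aperiodic.

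Assume $\sigma>0$. After reducing $t_*$, the Taylor expansion of $\lambda$ gives, for some $\rho_1<1$,
\begin{equation}\label{gauss}
|\psi_n(t)-e^{-n\sigma^2t^2/2}|\lesssim(n|t|^3+|t|)e^{-n\sigma^2t^2/4}+|t|\rho_1^n\qquad\text{for }|t|\le t_*.
\end{equation}
The integral of the right-hand side against $\dd t/|t|$ is $O(n^{-1/2})$. So (i) follows from Esseen's smoothing inequality.

Assume $\varphi$ is aperiodic. Let $g\in L^1(\R)$ be continuous, with compactly supported Fourier transform. Fourier inversion, \eqref{gauss} and Proposition \ref{prop-char}(ii) give, uniformly in $x$,
$$\sigma\sqrt{2\pi n}\,\lp\mu,g(S_n\varphi-x)\rp=e^{-x^2/(2\sigma^2n)}\int_\R g+o(1).$$
The indicator of $I$ lies between two such functions whose integrals are arbitrarily close. This proves (ii).

Gou\"ezel \cite[Theorem 1.2]{Gouezel} proved the invariance principle, with error $o(n^\beta)$ for every $\beta>m/(4m-4)$, for centred stationary processes in $L^m$, $m>2$, which satisfy his decorrelation condition. This condition is Proposition \ref{prop-char}(iii) for sequences $(t_j)$ that are constant on blocks, with the factor $n+n'$ replaced by the larger quantity $(1+\text{maximal block length})^{C\cdot\text{number of blocks}}$. Since $\varphi$ has moments of all orders, (iii) follows.

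Finally, let $\varphi$ be $\gamma$-H\"older. By Theorem \ref{thm-gap} and analytic perturbation theory, $U_{e^{z\varphi}}$ has a simple dominant eigenvalue $e^{P(z)}$ for small $z\in\C$. We have $\lp\mu,e^{zS_n\varphi}\rp=e^{nP(z)}(c(z)+o(1))$ uniformly, with $P$ and $c$ holomorphic and $c(0)=1$. Hence $P(z)=\sigma^2z^2/2+O(z^3)$. The local G\"artner-Ellis theorem \cite{HH} gives (iv), where $\mathcal I$ is the Legendre transform of $P$ near $0$.
\end{proof}

The rest of the paper is the proof of Proposition \ref{prop-char}.

\subsection{Products of weighted operators}

Fix a small constant $0<c\le1$, subject to finitely many conditions given below. For $\Lambda\ge1$, we say that an operator
$$V=(g_0\cL)(g_1\cL)\cdots(g_{n-1}\cL)=\Big(\prod_{j=0}^{n-1}g_j\circ f^j\Big)\cL^n$$
is a \emph{$\Lambda$-tapered product} of length $n$ if the $g_j$'s are smooth, with
$$|g_j|\le1\qquad\text{and}\qquad\|g_j\|_{\Cc^1}\le\Lambda e^{c\min(j,\,n-1-j)}.$$
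So the weights may be very irregular far from the two ends. Let $\nu_n$ denote the positive measure $\cL^n\omega^p\wedge\omega^{k-p}$.

\begin{lemma}\label{lem-taper}
There are constants $C_2,b_1>0$ with the following properties, uniformly in $n$.
\begin{enumerate}[label={\rm(\roman*)}]
\item Every $\Lambda$-tapered product has norm $\lesssim\Lambda^{C_2}$.
\item If $H\cL^n$ is a sum of at most $N$ such products of length $n$, then
$$\|H\cL^n\|\lesssim_\Lambda N\Big(\int|H|\,\dd\nu_n+\tau^n\Big)^{b_1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $V_i:=(g_i\cL)\cdots(g_{n-1}\cL)$. We first prove the weak bound
\begin{equation}\label{weak}
\|V_i\alpha\|_{\Cc^{-1}}\lesssim\Lambda\|\alpha\|_\cE.
\end{equation}
For an atom of type I, Lemma \ref{lem-pull} gives $\|V_i\beta\|_*\lesssim\|\beta\|_*$. For an atom of type II, we have
$$V_i\dd\eta=\dd(V_i\eta)-\sum_{j=i}^{n-1}(g_i\cL)\cdots(g_{j-1}\cL)\big(d_p^{-1}\dd(\chi g_j)\wedge f^*V_{j+1}\eta\big).$$
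By the same lemma, $\|V_i\eta\|_*\lesssim\|\eta\|_*$. Since $\eta$ has odd degree, the $j$-th term of the sum has $*$-norm $\lesssim\Lambda(e^c\tau)^{n-1-j}\|\eta\|_*$. So \eqref{weak} holds if $e^c\tau<1$.

Fix a large integer $n_0$, independent of $c$. When $i+n_0\le n$, write $V_i=AV_{i+n_0}$. By Proposition \ref{prop-key}, we have $\|(1-P_l)A\|\le1/2$ for some $l$ with $2^{bl}\lesssim\Lambda e^{ci}$. By \eqref{weak} and Proposition \ref{prop-kernel}, we have $\|P_lV_i\|\lesssim2^{(2k+3)l}\Lambda$. With $C_2:=1+(2k+3)/b$, we get
$$\|V_i\|\le\tfrac12\|V_{i+n_0}\|+C(\Lambda e^{ci})^{C_2}.$$
When $i+n_0>n$, we simply have $\|V_i\|\lesssim\Lambda$. If $e^{cC_2n_0}<2$, iterating the inequality gives (i).

(ii) Let $V$ be a $\Lambda$-tapered product. For $n_1\le n$, write $V=AV_{n_1}$. The product $V_{n_1}$ is $\Lambda e^{cn_1}$-tapered. So (i) and Proposition \ref{prop-key} give
$$\|(1-P_l)V\|\lesssim_\Lambda(\theta^{n_1}+C^{n_1}2^{-bl})\,e^{cC_2n_1}.$$
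Splitting $V$ at the other end gives the same bound for $V(1-P_l)$. We require $\theta e^{cC_2}<1$, and take for $n_1$ the integer part of a small multiple of $l$. We obtain $b_2>0$ such that both norms are $\lesssim_\Lambda2^{-b_2l}$ whenever $l\le n$.

Now let $R:=H\cL^n$ and $y:=\int|H|\,\dd\nu_n+\tau^n$. By (i), we may assume $y<1$. Let $\alpha$ be a smooth $2p$-form with $\|\alpha\|_\infty\le1$. Its $(p,p)$-component is dominated by $(C\omega^p,C\omega^p)$. For the other components, we use Lemma \ref{lem-pull} and $|H\chi_n|\le N$. This gives $\|R\alpha\|_{L^1}\lesssim Ny$. So $\|P_lRP_l\|\lesssim2^{(4k+6)l}Ny$, by Proposition \ref{prop-kernel}. Since $R=P_lRP_l+(1-P_l)R+P_lR(1-P_l)$, we get
$$\|R\|\lesssim_\Lambda N\big(2^{(4k+6)l}y+2^{-b_2l}\big)\qquad\text{for }l\le n.$$
Take for $l$ the integer part of a small multiple of $\log(1/y)$. We have $l\le n$ because $y\ge\tau^n$, and the assertion follows.
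\end{proof}

\subsection{A renewal expansion}

Fix $t_1\ge1$ and let $|t|\le t_1$. We group the times into blocks of a large length $L$, to be chosen in terms of $t_1$. Put $h_{-1}:=0$ and $h_m:=\varphi_{\lceil c(m+1)L\rceil}$ for $m\ge0$. Then $\varphi\circ f^j=\sum_{m\ge0}x_{j,m}$ in $L^1(\mu)$, where
$$x_{j,m}:=(h_m-h_{m-1})\circ f^j.$$
We call \emph{range} of $x_{j,m}$ the interval of integers $[\lfloor j/L\rfloor-m,\lfloor j/L\rfloor+m]$. Thus a more irregular term occupies more blocks.

Fix a set $\mathcal J\subset\Z$ of \emph{active} times. For integers $u\le v$, define on $X_0$
$$Z(u,v):=\exp\Big(it\sum x_{j,m}\Big),$$
where the sum is over the terms with $j\in\mathcal J$ and with range contained in $[u,v)$. For $u<v\le w$, put
$$W(u,v,w):=\frac{Z(u,w)}{Z(u,v)Z(v,w)}.$$
This function collects the terms whose range lies in $[u,w)$ and contains both $v-1$ and $v$. In particular $W(u,v,v)=1$. For $w>v$, set $D(u,v,w):=W(u,v,w)-W(u,v,w-1)$. By telescoping,
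$$Z(u,w)=Z(u,v)Z(v,w)+\sum_{v<v'\le w}Z(u,v)D(u,v,v')Z(v,w).$$
We apply this with $v=u+1$. In each term of the sum, we apply it again to $Z(v,w)$, cutting now at $v'$, and so on. We obtain
\begin{equation}\label{renewal}
Z(u,w)=\sum_{u<v\le w}\Gamma(u,v)Z(v,w),
\end{equation}
where
\begin{equation}\label{Gamma}
\Gamma(u,v):=\sum_{\substack{u=y_0<y_1<\dots<y_r=v\\ y_1=u+1}}\ \prod_{i=1}^rZ(y_{i-1},y_i)\prod_{i=1}^{r-1}D(y_{i-1},y_i,y_{i+1}).
\end{equation}
The corresponding operators on $\cE$ are
$$R(u,v):=\big(\Gamma(u,v)\circ f^{-uL}\big)\,\cL^{(v-u)L}.$$

\begin{lemma}\label{lem-cluster}
If $L$ is large enough, then for every $q\ge0$ we have $\|\partial_t^qR(u,v)\|\lesssim_{q,L}3^{-(v-u)}$, uniformly in $u,v,\mathcal J$ and $|t|\le t_1$.
\end{lemma}

\begin{proof}
Translating $\mathcal J$, we may assume $u=0$ and $v=y$. Expand each factor $D$ in \eqref{Gamma} as a difference. Then $\Gamma(0,y)$ becomes a sum of at most $4^y$ functions $\pm\exp(it\sum x_{j,m})$. In each exponent, a given term appears at most once, and its range lies in $[0,y)$. The latter condition implies $mL\le\min(j,yL-1-j)$. Since $\|h_m\|_{\Cc^1}\lesssim e^{c(m+1)L}$, the operator $R(0,y)$ is a sum of at most $4^y$ products that are $\Lambda$-tapered, with $\Lambda$ independent of $y$.

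We next estimate $\int|\Gamma(0,y)|\,\dd\nu_{yL}$, with constants independent of $L$. By Proposition \ref{prop-gap} and Lemma \ref{lem-mult}, every Lipschitz function $g$ satisfies $\|\cL^ng\cL^n\|\lesssim|\lp\mu,g\rp|+\rho^n\|g\|_{\rm Lip}$. We require $\rho e^{2c}<1$. Then there is $a_2>0$ such that
$$\big\|\cL^{mL}\,|h_m-h_{m-1}|\,\cL^{mL}\big\|\lesssim e^{-acmL}+(\rho e^{2c})^{mL}\lesssim e^{-a_2mL}\qquad\text{for }m\ge1.$$
Consider terms $x_{j_1,m_1},\dots,x_{j_N,m_N}$, with $j_1<\dots<j_N$ and $m_i\ge1$, whose ranges are disjoint subsets of $[0,y)$. With $g_i:=|h_{m_i}-h_{m_i-1}|$, we have
$$\prod_i|x_{j_i,m_i}|\cdot\cL^{yL}\omega^p=\cL^{j_1}g_1\cL^{j_2-j_1}g_2\cdots g_N\cL^{yL-j_N}\omega^p.$$
The hypothesis on the ranges gives $j_1\ge m_1L$, $j_{i+1}-j_i\ge(m_i+m_{i+1})L$ and $yL-j_N\ge m_NL$. As the powers of $\cL$ are bounded, we deduce that
\begin{equation}\label{factor}
\int\prod_i|x_{j_i,m_i}|\,\dd\nu_{yL}\le C^{N+1}\prod_ie^{-a_2m_iL}.
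\end{equation}

Fix a subdivision $(y_i)$ in \eqref{Gamma}. We have $|D(y_{i-1},y_i,y_{i+1})|\le t_1\sum|x_{j,m}|$, where the sum is over the terms whose range lies in $[y_{i-1},y_{i+1})$ and contains both $y_i-1$ and $y_{i+1}-1$. These terms satisfy $2m\ge y_{i+1}-y_i$, and there are at most $L$ of them for each $m$. For indices $i$ of the same parity, the intervals $[y_{i-1},y_{i+1})$ are disjoint. For one of the two parities, the lengths $y_{i+1}-y_i$ add up to at least $(y-1)/2$. We use the bound above for the factors $D$ of this parity, and $|D|\le2$ for the others. Applying \eqref{factor} and summing over the subdivisions, we get
$$\int|\Gamma(0,y)|\,\dd\nu_{yL}\le(C't_1L)^y\,e^{-a_2L(y-1)/4}.$$
Hence, if $L$ is large, Lemma \ref{lem-taper}(ii) gives
$$\|R(0,y)\|\lesssim_L4^y\big((C't_1Le^{-a_2L/4})^y+\tau^{Ly}\big)^{b_1}\lesssim4^{-y}.$$

It remains to treat the derivatives. Since $\|h_m\|_\infty\lesssim_Lm+1$, each exponent $\sum x_{j,m}$ above is $O(y^3)$. So Lemma \ref{lem-mult} gives the crude bound $\|\partial_t^{q'}R(0,y)\|\lesssim_{q',L}y^{3q'}C_L^y$, where $C_L$ does not depend on $q'$. By the Landau-Kolmogorov inequality on $[-t_1,t_1]$, for $q<q'$ we have
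$$\|\partial_t^qR(0,y)\|\lesssim_{q',L}4^{-y(1-q/q')}\,y^{3q}\,C_L^{yq/q'}.$$
We conclude by taking $q'$ large.
\end{proof}

We can now argue as in operator renewal theory, a method introduced in dynamics by Sarig \cite{Sarig}.

\begin{proof}[End of the proof of Proposition \ref{prop-char}]
We start with (iii). Replacing $\varphi$ by $\varphi_m$ changes the covariance by $O((n+n')e^{-am})$. The new covariance equals $\ell\big(V(\cL^q-\Pi)V'\be\big)$, where $V$ and $V'$ are $Ce^m$-tapered products. By Lemma \ref{lem-taper}(i), it is $O(e^{2C_2m}\rho^q)$. It suffices to take $m$ close to a small multiple of $q$.

\smallskip

For $\mathcal J=\Z$, put $R_y:=R(0,y)$ and $T_y:=Z(0,y)\cL^{yL}$. By \eqref{renewal}, we have
\begin{equation}\label{T-renewal}
T_0=1\qquad\text{and}\qquad T_y=\sum_{v=1}^yR_vT_{y-v}.
\end{equation}
Now write $n=NL+n'$ with $0\le n'<L$, and take $\mathcal J=[0,n)$. Then $\psi_n(t)$ is the limit of $\lp\mu,Z(-m,N+m)\rp$ as $m\to\infty$. By \eqref{renewal} and Proposition \ref{prop-gap}, this integral is the sum of the numbers
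$$\ell\big(R(y_0,y_1)\cdots R(y_{r-1},y_r)\be\big)$$
over all subdivisions $-m=y_0<\dots<y_r=N+m$. If $0\le u<v\le N$, then $R(u,v)=R_{v-u}$. If $v\le0$ or $u>N$, then $R(u,v)$ equals $\cL^L$ when $v=u+1$, and $0$ otherwise. We sort the subdivisions according to their first point $u$ and their last point $N-w$ in $[0,N]$. Those with no point in $[0,N]$ contribute $O(3^{-N})$. We obtain
\begin{equation}\label{psi}
\psi_n(t)=\sum_{u+y+w=N}\ell_u(T_y\be_w)+O(3^{-N}),
\end{equation}
where
$$\ell_u:=\sum_{u'<0}\ell\circ R(u',u)\qquad\text{and}\qquad\be_w:=\sum_{v'>N}R(N-w,v')\be.$$
The functional $\ell_u$ does not depend on $n$, and $\be_w$ depends on $n$ only through $n'$. By Lemma \ref{lem-cluster}, $\ell_u=O(3^{-u})$ and $\be_w=O(3^{-w})$. These bounds, and the one in \eqref{psi}, also hold for all derivatives in $t$.

\smallskip

We prove (i). Consider the operator on $\ell^1(\N,\cE)$ given by
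$$\cM_t(\alpha_0,\alpha_1,\dots):=\Big(\sum_{y\ge1}2^{y-1}R_y\alpha_{y-1},\ \frac{\alpha_0}2,\ \frac{\alpha_1}2,\ \dots\Big).$$
It is smooth in $t$ by Lemma \ref{lem-cluster}. By \eqref{T-renewal}, the first entry of $\cM_t^y(\alpha,0,\dots)$ is $T_y\alpha$. At $t=0$ we have $R_1=\cL^L$ and $R_y=0$ for $y\ge2$. So $\cM_0$ is triangular, its diagonal blocks being $\cL^L$ and half of a shift. Thus $1$ is a simple eigenvalue of $\cM_0$, and the rest of the spectrum lies in a smaller disc. By perturbation theory, for small $t$ we have $T_y=\lambda(t)^{Ly}\Pi_t$ up to an error which is exponentially small in $y$ for the $\Cc^2$ norm. Here $\lambda$ and the operators $\Pi_t$ are smooth in $t$, $\lambda(0)=1$, and we may assume $|\lambda|^L>1/2$. Inserting this in \eqref{psi} gives (i), with
$$c_n:=\lambda^{-n'}\sum_{u,w\ge0}\lambda^{-L(u+w)}\,\ell_u(\Pi_t\be_w).$$

\smallskip

We finally prove (ii). Choose $t_1$ so that the given compact set lies in $[-t_1,t_1]$, and fix $t$ in this set. By \eqref{ess}, we have $\|R_y\|_\ess\le C(4\theta^L)^y$ with $C$ independent of $L$. So, if $L$ is large, the operator $\widehat R(z):=\sum_{y\ge1}z^yR_y$ has essential norm less than $1$ for $|z|<2$. Then $1-\widehat R(z)$ is a Fredholm operator. By the analytic Fredholm theorem and \eqref{T-renewal}, the series
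$$\widehat T(z):=\sum_{y\ge0}z^yT_y=(1-\widehat R(z))^{-1}$$
extends meromorphically to $\{|z|<2\}$. As in the proof of Theorem \ref{thm-gap}, it preserves $\cE_1$ and $\cE_0$, so it induces a meromorphic family of operators on $\cB$.

We claim that this family has no pole in the closed unit disc. By the definition of $\cB$, it is enough to check this for the scalar functions $\ell(g'\widehat T(z)(g\be))$, with $g,g'\in\Cc^\gamma(X)$. Their Taylor coefficients are the bounded numbers
$$a_y:=\big\lp\mu,\ g'\cdot Z(0,y)\cdot(g\circ f^{yL})\big\rp,\qquad\text{with }\mathcal J=\Z.$$
The series
$$b_-:=\sum_{j\ge0}(h_{\lfloor j/L\rfloor}-\varphi)\circ f^j\qquad\text{and}\qquad b_+:=\sum_{j<0}(h_{-1-\lfloor j/L\rfloor}-\varphi)\circ f^j$$
converge in $L^1(\mu)$, and the sum defining $Z(0,y)$ equals $S_{yL}\varphi+b_-+b_+\circ f^{yL}+o(1)$ in $L^1(\mu)$. Let $\mathcal U$ be the unitary operator $h\mapsto e^{it\varphi}\,(h\circ f)$ of $L^2(\mu)$. Then
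$$a_y=\big\lp\mu,\ g'e^{itb_-}\cdot\mathcal U^{yL}(ge^{itb_+})\big\rp+o(1).$$
By ergodicity, an eigenfunction of $\mathcal U$ would have constant modulus, which aperiodicity excludes. So the spectral measures of $\mathcal U$, and hence those of $\mathcal U^L$, have no atoms. By Wiener's lemma, the Ces\`aro means of $|a_y|$ tend to $0$. Therefore $\sum a_yz^y$ is holomorphic in the unit disc, and it is $o((1-|z|)^{-1})$ near the boundary. The claim follows.

Thus $1-\widehat R(z)$ is invertible on $\cB$ for $|z|\le1$ and for all $t$ in our compact set. By continuity, the inverse is uniformly bounded on a slightly larger disc. By Cauchy's formula, the norm of $T_y$ on $\cB$ decays exponentially, uniformly in $t$. Since $\be_w\in\cE_1$ and $\ell_u$ vanishes on $\cE_0$, assertion (ii) follows from \eqref{psi}.
\end{proof}

\begin{remark}\rm
The proofs of Lemma \ref{lem-mult} and Proposition \ref{prop-key} use the dynamics only through (F1). So the estimate \eqref{ess} also holds for every surjective holomorphic self-map of a compact K\"ahler manifold with one dynamical degree larger than the others. We do not claim that the bound $\delta^{\gamma/4}$ is optimal. Problems 6 and 7 of \cite{list} are also posed for the equilibrium states of non-constant potentials, which we have not treated here.
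\end{remark}

\end{document}
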